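# Singularity of Random Matrix Products in Lattices of Rank at Most Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every finitely supported Zariski-dense random walk on a nonuniform lattice of real rank at most three has a singular harmonic measure, whose dimension is less than that of the flag manifold. This establishes the conjecture of Kaimanovich and Le Prince for such lattices, among them $SL_4(\mathbb Z)$ and $Sp_6(\mathbb Z)$.

## §1. Introduction

A continued fraction with independent digits records the limiting direction of a product of random $2\times2$ matrices, and one would like to know when such a limit can have a density. Lyons (2000) considered $[1,X_1,1,X_2,\dots]$ with $X_i$ equally likely to be $0$ or $\alpha$. He deduced singularity, and dimension less than 1, from the inequality $\log2<2\lambda_\alpha$ between entropy and Lyapunov exponent. Our subject is the corresponding inequality for larger matrices with integer entries.

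Let $G$ be a connected semisimple Lie group with finite center, and let $B$ be its full flag manifold. Let $\mu$ be a finitely supported probability measure on $G$. We assume that $\mu$ is *Zariski dense*, meaning that its support generates a Zariski-dense subgroup of the adjoint group. If $g_1,g_2,\dots$ are independent with law $\mu$, then $x_n:=g_1\cdots g_n$ converges to a random point of $B$. The law $\nu$ of this point, the *harmonic measure*, is the unique $\mu$-stationary measure on $B$.

Write $h$ for the asymptotic entropy of the walk, $\lambda$ for its Lyapunov vector, and $2\rho$ for the sum of the positive roots, with multiplicity. Then $2\rho(\lambda)$ is the rate at which $x_n$ contracts volume on $B$. For $SL_d(\mathbb R)$, it equals $\sum_{i<j}(\lambda_i-\lambda_j)$.

Furstenberg (1971) constructed walks on lattices for which $\nu$ is absolutely continuous, but their supports are infinite. Kaimanovich and Le Prince (2011) conjectured that finite support forces singularity. This is false if the walk is not required to live on a discrete group (Bárány, Pollicott and Simon 1 (2012), Bourgain (2012), Benoist and Quint (2018)), so the conjecture is now posed for discrete groups. We prove it, in a stronger form, for the following lattices.

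**Theorem 1.1.** *Suppose that $G$ has real rank at most $3$ and that $\Gamma$ is a lattice in $G$ that is not cocompact. Then for every finitely supported Zariski-dense probability measure $\mu$ on $\Gamma$,*
$$h<2\rho(\lambda).$$
*The harmonic measure is singular with respect to Lebesgue measure, and it is carried by a set of Hausdorff dimension less than $\dim B$.*

Rank three is the borderline case of the argument and the most delicate. For $SL_4(\mathbb Z)$, the theorem says that $h<3\lambda_1+\lambda_2-\lambda_3-3\lambda_4$ and $\dim\nu<6$. It also applies to $Sp_4(\mathbb Z)$, to $Sp_6(\mathbb Z)$, and to $SL_2(\mathcal O)$, where $\mathcal O$ is the ring of integers of a totally real quadratic or cubic field. The last case includes joint laws of the Galois conjugates of random continued fractions with digits in $\mathcal O$.

In rank one, results of this type go back to Chatterji (1966) for ordinary continued fractions and to Guivarc'h and Le Jan (1993) for nonuniform lattices in $SL_2(\mathbb R)$. See Randecker and Tiozzo (2021) for hyperbolic spaces of higher dimension. Cocompact Fuchsian groups were settled recently by Bénard (2026) and by Kosenko and Tiozzo (2026), and cocompact Kleinian groups by Bogachev (2026).

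In higher rank, Kaimanovich and Le Prince produced some walks with singular $\nu$. Kim and Zimmer (2025), and for symmetric walks Lee, Tiozzo and Van Limbeek (2025), proved singularity when $G$ has property (T) and the support generates a Zariski-dense discrete group of infinite covolume. None of these works settles the conjecture for an irreducible lattice of higher rank. Combining Theorem 1.1 with the theorem of Kim and Zimmer gives:

**Corollary 1.2.** *Let $G$ be simple of real rank $2$ or $3$. If $\mu$ has finite support that generates a Zariski-dense discrete subgroup that is not cocompact, then $\nu$ is singular.*

We make no claim about cocompact lattices, or about rank at least four.

Here is the idea of the proof. The two ends of a bi-infinite walk span a flat, which we project to $\Gamma\backslash G$. If $h=2\rho(\lambda)$, then away from the path of the walk, the flat looks Haar distributed. The total bias that a test function sees near the path is then a finite number, which we call its *charge*. In rank at most three, a nonzero charge would be so easy to detect that it would lower the entropy. Hence all charges vanish. Applied to products of two test functions, this shows that, in one of the two directions of time, local averages along the flat equidistribute exponentially fast. That is impossible, because a walk with bounded steps must go around the places where the flat enters a cusp.

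The role of the rank is that of the dimension for directed polymers (Comets and Vargas 2006, Lacoin 2010). From Lacoin we borrow the use of a linear statistic, and of a quadratic one in the critical dimension. Similar statistics detect the trail of a walk in Arias-Castro, Candès, Helgason and Zeitouni (2008) and in Berger and Peres (2013). Lemma 3.2 combines the Cauchy–Schwarz inequality with mixing, in the spirit of Venkatesh (2010).

Section 2 sets up the random flat, and Sections 3 and 4 draw consequences of full entropy. The cusp enters only in Section 5.

## §2. Random Flats

Until the end of Section 5, we suppose that $G$ has trivial center and no compact factors and that $\Gamma$ is irreducible. The rank is $r\le3$. The letters $C,c$ denote positive constants that may depend on $G,\Gamma,\mu$ and on parameters already fixed.

Write $G=KAN$. Let $M$ be the centralizer of $A$ in $K$, let $w_0\in K$ represent the longest Weyl element, and put $\bar N:=w_0Nw_0^{-1}$. Then $B=G/MAN=K/M$, with base point $\eta_0$ and $K$-invariant probability measure $m$. Choose $k_\eta\in K$ with $k_\eta\eta_0=\eta$. Define $\sigma(g,\eta)\in\mathfrak a$ and $\kappa(g)\in\mathfrak a^+$, the closed chamber, by
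$$gk_\eta\in Ke^{\sigma(g,\eta)}N,\qquad g\in Ke^{\kappa(g)}K .$$
Give $G$ a left-invariant, right-$K$-invariant Riemannian metric for which $|g|:=|\kappa(g)|$ is the distance from $K$ to $gK$. Put
$$J(g,\eta):=\frac{d(gm)}{dm}(\eta)=e^{-2\rho\sigma(g^{-1},\eta)},\qquad W(g):=e^{2\rho\kappa(g)}=W(g^{-1}).$$
For every $\eta$ and $n\ge1$,
$$\sum_{x\in\Gamma,\ |x|\le n}J(x,\eta)/W(x)\le Cn^r. \tag{2.1}$$
Indeed, by discreteness, the sum is at most a constant times the corresponding integral over $\{|g|\le n+1\}$. The average of $J(kg,\eta)$ over $k\in K$ is 1, and Haar measure has density at most $CW$ in polar coordinates.

We use the following standard facts, for which see Benoist and Quint (2016). They hold equally for the reflected measure $\check\mu$, whose harmonic measure we call $\check\nu$. The vector $\lambda$ is interior to $\mathfrak a^+$. Uniformly in $\zeta,\zeta'\in B$ and $g\in G$,
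$$\mathbf P\big[|\sigma(x_n,\zeta)-n\lambda|>\delta n\big]\le Ce^{-cn}\quad\text{for each }\delta>0, \tag{2.2}$$
$$\mathbf E\,\mathrm{dist}(x_n\zeta,x_n\zeta')\le Ce^{-cn}, \tag{2.3}$$
$$\nu\{\zeta:\ |\sigma(g,\zeta)-\kappa(g)|>s\}\le Ce^{-cs}. \tag{2.4}$$
The last is a form of Guivarc'h's Hölder regularity of $\nu$. In a suitable basis, the coordinates of $\sigma(g,\zeta)-\kappa(g)$ are $\log\|\bar gv_\zeta\|$. Here $\bar g$ is the matrix of $g$ in a proximal irreducible representation, divided by its norm, and $v_\zeta$ is a unit vector in the line determined by $\zeta$.

For small $\theta>0$ and $t$ near $0$ in $\mathfrak a^*_{\mathbb C}$, the operators $\mathcal P_tf(\zeta):=\sum_g\mu(g)e^{it(\sigma(g,\zeta))}f(g\zeta)$ on $C^\theta(B)$ satisfy
$$\mathcal P_t^n=\Lambda(t)^n\pi_t+O(e^{-cn}),\qquad \log\Lambda(t)=it(\lambda)-\tfrac12Q(t)+O(|t|^3). \tag{2.5}$$
Here $\Lambda$ and the rank-one projections $\pi_t$ are holomorphic, and $\pi_0f=\int f\,d\nu$. The quadratic form $Q$ is positive definite on $\mathfrak a^*$, and the central limit theorem holds with this covariance.

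Now let $(g_n)_{n\in\mathbb Z}$ be i.i.d. with law $\mu$. Let $T$ be the shift, $x_0:=e$, and $x_n=x_{n-1}g_n$ for all $n$. The *past* is $(g_n)_{n\le0}$ and the *future* is $(g_n)_{n\ge1}$. The limits $\xi$ and $\eta$ of $x_n$ as $n\to-\infty$ and $n\to\infty$ are independent, with laws $\check\nu$ and $\nu$, and are a.s. opposite flags. So there is $F=F(\xi,\eta)\in KN$, unique modulo $M$, with
$$F\eta_0=\eta,\qquad Fw_0\eta_0=\xi .$$
Put $u:=|F|$, and define $\Delta\in\mathfrak a$ by $F\in K\bar Ne^{\Delta}$.

The map $(\xi,\eta,a)\mapsto Fe^a$ gives smooth coordinates on $G/M$, with distortion at most $Ce^{C|g|}$ at $g$. Also, $e^u$ is bounded by a power of the reciprocal of the generalized minors that measure transversality of $\xi$ and $\eta$. Hölder regularity of $\check\nu$ therefore gives
$$\mathbf P[u>s\mid\text{future}]\le Ce^{-cs}. \tag{2.6}$$

Define
$$S_n:=-\sigma(x_n^{-1},\eta),\qquad \Omega:=\Gamma\backslash G,\qquad Y(a):=\Gamma Fe^a\in\Omega/M .$$
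Then $S_n=\sigma(x_n,\eta\circ T^n)$ is an additive cocycle with bounded increments and mean $n\lambda$. On $Y$, $u$, and the variables $\chi,\Phi$ below, a subscript $k$ denotes composition with $T^k$. Since $x_k(F\circ T^k)=Fe^{S_k}$, we have
$$Y_k(y)=Y(S_k+y),\qquad |u_{k+1}-u_k|\le C .$$

Let $\mathrm{mar}(a)$ be the minimum of $\alpha(a)$ over the simple roots $\alpha$. Conjugation by $e^{-a}$ contracts $N$, and conjugation by $e^a$ contracts $\bar N$. Hence there is a constant $C_*$ such that if $\mathrm{mar}(a)\ge C_*u$, then
$$\mathrm{dist}\big(Y(a),\Gamma k_\eta e^a\big)+\mathrm{dist}\big(Y(-a-\Delta),\Gamma k_\xi w_0^{-1}e^{-a}\big)\le Ce^{C_*u-\mathrm{mar}(a)}. \tag{2.7}$$

We cut the flat into slabs, one for each step. Put $\tau:=\rho/\rho(\lambda)$, $\Theta(s):=\min(1,\max(0,s))$, and
$$\chi(y):=\Theta(\tau(y))-\Theta(\tau(y-S_1)).$$
This vanishes outside a fixed slab $\mathcal S:=\{|\tau|\le C\}$. Moreover,
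$$\sum_{k_1\le k<k_2}\chi_k(a-S_k)=\Theta(\tau(a-S_{k_1}))-\Theta(\tau(a-S_{k_2})),\qquad\sum_{k\in\mathbb Z}\chi_k(a-S_k)=1. \tag{2.8}$$

For a function on $\Omega$, let $\|\varphi\|$ be its supremum norm plus its Lipschitz constant. Integrals over $\Omega$ are taken with Haar probability measure. We need mixing in the following form. If $k\le8$, $\int\varphi_1=0$, and $b_1,\dots,b_k\in G$ satisfy $\mathrm{dist}(b_1,b_j)\ge L$ for all $j\ne1$, then
$$\Big|\int_\Omega\prod_{j\le k}\varphi_j(xb_j)\,dx\Big|\le Ce^{-cL}\prod_j\|\varphi_j\|. \tag{2.9}$$

To justify this, recall that $L^2(\Omega)$ has a strong spectral gap; see the introduction of Kelmer and Sarnak (2009). Björklund, Einsiedler and Gorodnik (2020) then show that for smooth compactly supported $\varphi_j$, the integral differs from $\prod\int\varphi_j$ by at most $C\exp(-c\min_{i\ne j}\mathrm{dist}(b_i,b_j))$ times a product of Sobolev norms. Smoothing and truncation extend this to the norms $\|\varphi_j\|$, since the volume of $\Omega$ outside a ball decays exponentially (Kleinbock and Margulis 1999). Now (2.9) follows by induction on $k$. Either all the points are $\delta L$ apart, or two of $b_2,\dots,b_k$ can be merged at the cost of a factor $e^{C\delta L}$ in the norms.

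A *test function* is a real, right-$M$-invariant $\varphi$ with $\|\varphi\|<\infty$ and $\int\varphi=0$. We write
$$\Phi(y):=\chi(y)\varphi(Y(y)),\qquad R_\varphi(z):=\int_\Omega\varphi(x)\varphi(xe^z)\,dx .$$

Let $\mathcal F_k$ be generated by $(g_j)_{|j|\le k}$. For a small fixed $c_0>0$, put
$$\|U\|_{\rm loc}:=\|U\|_2+\sup_{k\ge0}e^{c_0k}\big\|U-\mathbf E[U\mid\mathcal F_k]\big\|_2 .$$
By (2.3) and (2.6), resampling the steps outside $[-k,k]$ moves $F$ by an exponentially small amount, except with exponentially small probability. Hence $\|\Phi(y)\|_{\rm loc}\le Ce^{C|y|}\|\varphi\|$, and $\|e^{it(\Delta)}\|_{\rm loc}\le C$ for small complex $t$.

**Lemma 2.1.** *For $t$ in a complex neighborhood of $0$, there are linear functionals $\ell_t^\pm$, holomorphic in $t$ and uniformly bounded for $\|\cdot\|_{\rm loc}$, such that $\ell_0^\pm=\mathbf E$ and, for $l\ge0$,*
$$\mathbf E\big[Ue^{it(S_l)}\,V\circ T^l\big]=\Lambda(t)^l\,\ell_t^-(U)\,\ell_t^+(V)+O\big(e^{-cl}\|U\|_{\rm loc}\|V\|_{\rm loc}\big).$$

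*Proof.* Expand $U$ and $V$ into martingale differences $U^{(k)},V^{(j)}$ along $(\mathcal F_k)$. If $k+j<l$, then by independence, the contribution of this pair is
$$\mathbf E\big[(\mathcal P_t^{\,l-k-j-1}f)(\eta\circ T^{-j-1})\,e^{-it(S_{-j-1})}\,V^{(j)}\big],\qquad f(\zeta):=\mathbf E\big[U^{(k)}e^{it(\sigma(x_k,\zeta))}\big].$$
We have $\|f\|_{C^\theta}\le Ce^{C(\theta+|t|)k}\|U^{(k)}\|_2$. Insert (2.5). Since $\pi_t$ has rank one, the main term is $\Lambda(t)^l$ times a functional of $U^{(k)}$ times a functional of $V^{(j)}$.

Define $\ell^\pm_t$ by summing these functionals. The series converge geometrically if $\theta$ and $|t|$ are small compared with $c_0$. Use (2.5) for the pairs with $k,j\le l/3$. The remaining pairs contribute $O(e^{-cl})$ to each side, by the Cauchy–Schwarz inequality on the left. ∎

Finally, let $\Pi\ge1$ be continuous on $B$. By (2.1), the mean of
$$\frac{\int\Pi\,d(x_nm)}{W(x_n)\,\mu^{*n}(x_n)}$$
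is at most $Cn^r\int\Pi\,dm$. The entropy of $x_n$ is at least $nh$, and $\mathbf E\log W(x_n)\le2\rho(\lambda)n+C$ by (2.4). Jensen's inequality therefore gives, for $n\ge2$,
$$nh+\mathbf E\int\log\Pi\,d(x_nm)\le2\rho(\lambda)n+\log\int\Pi\,dm+C\log n. \tag{2.10}$$
Taking $\Pi=1$ recovers the known inequality $h\le2\rho(\lambda)$, valid for every lattice.

## §3. Equidistribution Away from the PathIn this section and the next, **we assume that $h=2\rho(\lambda)$**. The same equality then holds for $\check\mu$.

**Lemma 3.1.** *For each $\epsilon>0$, there are events $E_k$, determined by $g_1,\dots,g_k$, such that $\mathbf P[E_k^c]\le Ce^{-ck}$ and*
$$\sup_\zeta\mathbf E\big[\mathbf 1_{E_k}J(x_k,\zeta)\big]\le Ce^{\epsilon k}.$$
*The same holds for the reflected walk.*

*Proof.* Call $x$ good if $\mu^{*n}(x)W(x)\le e^{\epsilon n}$. By the Shannon theorem for random walks (Kaimanovich and Vershik 1983), $x_n$ is good with probability at least $1-\epsilon/2$ for large $n$. By (2.1), the sum of $\mu^{*n}(x)J(x,\zeta)$ over good $x$ is at most $Cn^re^{\epsilon n}$. The sum over all $x$ is at most $e^{Cn}$.

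Fix a large $n$ and cut $g_1,\dots,g_k$ into blocks of length $n$ and a remainder. Let $E_k$ be the event that at most a proportion $\epsilon$ of the blocks are not good. Its complement has exponentially small probability. Since $J$ is a multiplicative cocycle, the expectation in question is at most
$$e^{Cn}(2Cn^re^{\epsilon n})^{k/n}e^{C\epsilon k}.$$
Rescaling $\epsilon$ completes the proof. ∎

The next lemma says that a point of the flat far to the side of the walk is equidistributed, even if the past and future are separately biased. Let $\varphi$ be a test function and $\varphi'$ a real $M$-invariant function, with $\|\varphi\|,\|\varphi'\|\le1$. Put $R(z):=\int\varphi(x)\varphi'(xe^z)\,dx$.

**Lemma 3.2.** *Fix $C_1$. Let $y\in\mathcal S$, $L:=|y|$ and $|z|\le C_1L$. If $U^-$ and $U^+$ are functions of the past and future, respectively, and are bounded by $1$, then*
$$\Big|\mathbf E\Big[U^-U^+\big(\varphi(Y(y))\varphi'(Y(z))-R(z-y)\big)\Big]\Big|\le Ce^{-cL}.$$

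*Proof.* We may assume that $L$ is large, so $r\ge2$.

First suppose that $|z-y|\ge\delta L$ for a fixed $\delta>0$. Then $R(z-y)$ is exponentially small, so we must bound $\mathbf E[U^-U^+\Psi(F)]$, where
$$\Psi(g):=\varphi(\Gamma ge^y)\,\varphi'(\Gamma ge^z).$$

Let $\epsilon>0$ be small. Multiply $\Psi(F)$ by $\Theta(\epsilon L-u)$, and replace $\Psi(F)$ by a smooth average of $\Psi(Fe^a)$ over $|a|\le e^{-\epsilon L}$. Both changes cost exponentially little, by (2.6) and because $\Psi$ is 2-Lipschitz along $A$. The result is a function of $(\xi,\eta)$ with Lipschitz constant at most $e^{CL}$.

By (2.3), for $k$ a large fixed multiple of $L$, we may replace $\eta$ and $\xi$ in this function by $x_k\zeta$ and $x_{-k}\zeta'$. Here $\zeta,\zeta'$ are independent of everything else and have law $m$. We may also restrict to the events of Lemma 3.1. Since past and future are independent, our expectation is, up to an exponentially small error,
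$$I:=\int_Gf^-(gw_0\eta_0)\,f^+(g\eta_0)\,w(g)\,\Psi(g)\,dg .$$
Here $|f^\pm|\le Ce^{\epsilon L}$, while $w$ is supported in $\{|g|\le\epsilon L+1\}$ and has supremum and Lipschitz constant at most $Ce^{C\epsilon L}$.

Since $y\in\mathcal S$ and $\tau$ is a positive combination of all the simple roots, there are simple roots with $\alpha(y)\le-c_1L$ and $\beta(y)\ge c_1L$. Choose unit vectors $X\in\mathfrak g_\alpha$ and $X'\in\mathfrak g_{-\beta}$. They commute, because $\alpha-\beta$ is not a root. For $s,s'\in[0,e^{\delta_1L}]$, where $\delta_1<c_1/2$, put
$$b(s,s'):=\exp(sX+s'X').$$
The element $e^yb(s,s')e^{-y}$ is within $Ce^{-c_1L/2}$ of the identity. Multiply $g$ on the right by this element in $I$, and average over $s,s'$. We may leave $w$ unchanged at a cost of $Ce^{C\epsilon L-c_1L/2}$.

Now $\exp(\mathbb RX)$ fixes $\eta_0$ and $\exp(\mathbb RX')$ fixes $w_0\eta_0$. Thus, for fixed $g$, the factor $f^-$ depends only on $s$ and the factor $f^+$ only on $s'$. Two applications of the Cauchy–Schwarz inequality remove them. Using $\sum_{\gamma\in\Gamma}|w(\gamma g)|\le Ce^{C\epsilon L}$ and Hölder's inequality, we obtain
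$$|I|\le Ce^{C\epsilon L}\Big(e^{-c_1L/2}+\Big[\operatorname*{avg}_{s_1,s_2,s_1',s_2'}\int_\Omega\prod_{i,j=1}^2\varphi(xb_{ij})\,\varphi'(xb_{ij}e^{z-y})\,dx\Big]^{1/4}\Big),$$
where $b_{ij}:=b(s_i,s_j')$.

Outside a proportion $Ce^{-\delta_1L/2}$ of the parameters, both $|s_1-s_2|$ and $|s_1'-s_2'|$ exceed $e^{\delta_1L/2}$. Then $b_{11}$ is at distance at least $c\delta_1L$ from the other $b_{ij}$. It is also at distance at least $\delta L-C\delta_1L$ from every $b_{ij}e^{z-y}$. Choose $\delta_1$ small compared with $\delta$, apply (2.9), and then choose $\epsilon$ small compared with $\delta_1$. This proves the lemma when $|z-y|\ge\delta L$.

In particular, the lemma holds for $\varphi'=1$, on taking $z=0$. If $|z-y|<\delta L$, apply that case to the test function $\varphi\cdot\varphi'(\,\cdot\,e^{z-y})-R(z-y)$. Its norm is at most $Ce^{C\delta L}$, which is harmless for small $\delta$. ∎

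We need a version in which the second point is placed relative to the walk at another time.

**Proposition 3.3.** *Let $k,l\in\mathbb Z$ and $t,t'\in\mathfrak a^*_{\mathbb C}$. Put*
$$Z:=e^{it(S_k)+it'(S_l)}f(S_1,S_{l+1}-S_l),$$
*where $f$ is $1$-Lipschitz and bounded by $1$. For $y\in\mathcal S$ and $|y'|\le|y|$,*
$$\Big|\mathbf E\Big[Z\big(\varphi(Y(y))\varphi'(Y_l(y'))-R(S_l+y'-y)\big)\Big]\Big|\le C(1+|t|+|t'|)\,e^{C|k||\mathrm{Im}\,t|+C|l||\mathrm{Im}\,t'|}\,e^{-c|y|}.$$

*Proof.* Call a random vector *tame* if for each $\epsilon\in(0,1/2)$ one can partition the past and the future into at most $C\epsilon^{-C}$ events each, so that, outside an event of probability $\epsilon$, the vector is within $\epsilon$ of a vector that is constant on each product cell.

Bounded functions of the past alone, or of the future alone, are tame. So is $\Delta$, by (2.6). For $j\ge0$, $S_j$ is a function of the future. For $j<0$, $S_j$ is the function $-\kappa(x_j^{-1})$ of the past plus a vector that is tame uniformly in $j$. To see this, use (2.4), and partition according to the approximate values of $\eta$ and of the normalized matrices of $x_j^{-1}$. It follows that the increments $S_{j+1}-S_j$ are uniformly tame too.

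Put $L:=|y|$ and $\epsilon:=e^{-\delta L}$. Replacing tame vectors by their approximants turns $Z$ into a sum of $C\epsilon^{-C}$ products $U^-U^+$. The $L^1$ error is at most $C\epsilon$ times the prefactor in the statement, and each product is bounded by that prefactor. Fix a large $C_1$.

If $|l|\le C_1L$, then $|S_l|\le CL$. By refining the partitions, we may also replace $S_l$ by a constant on each of $CL^C\epsilon^{-C}$ cells. This is allowed because $\varphi'(Y(\cdot))$ and $R$ are 1-Lipschitz on $\mathfrak a$. Apply Lemma 3.2 on each cell.

If $|l|>C_1L$, then outside an event of probability $Ce^{-cL}$, the term $R(S_l+y'-y)$ is exponentially small. Also, by (2.2), (2.6) and (2.7), $Y_l(y')$ is then within $Ce^{-L}$ of
$$\Gamma k_\eta e^{S_l+y'}\quad(l>0),\qquad\text{or of}\qquad\Gamma k_\xi w_0^{-1}e^{S_l+y'+\Delta}\quad(l<0).$$
The first point is a function of the future. After tame vectors are replaced by their approximants, the second is a function of the past on each cell. Absorb $\varphi'$ into $U^+$ or $U^-$, and apply Lemma 3.2 with $\varphi'=1$.

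In both cases, a small enough $\delta$ gives the result. ∎

By stationarity, either of the two points may be placed at time 0. When $\varphi'=\varphi$, we choose the one with the larger of $|y|,|y'|$, and so obtain decay $e^{-c(|y|+|y'|)}$ for all $y,y'\in\mathcal S$.

## §4. The Charge

Define the *charge* of a test function by
$$q(\varphi):=\int_{\mathcal S}\mathbf E\,\Phi(y)\,dy .$$
By Proposition 3.3 with $\varphi'=1$, the integrand is at most $Ce^{-c|y|}\|\varphi\|$ in absolute value. More generally, for $t$ in a small complex neighborhood of $0$,
$$|\ell_t^\pm(\Phi(y))|\le Ce^{-c|y|}\|\varphi\|. \tag{4.1}$$
Indeed, apply Lemma 2.1 with one of $U,V$ equal to $\Phi(y)$ and the other equal to 1, and with $l$ a large multiple of $|y|$. Then bound its left side by Proposition 3.3.

Consequently, the functions
$$q^\pm(t):=\int_{\mathcal S}e^{\pm it(y)}\,\ell_t^\pm(\Phi(y))\,dy$$
are holomorphic and bounded by $C\|\varphi\|$ on a neighborhood of $0$ that does not depend on $\varphi$. We have $q^\pm(0)=q(\varphi)$.

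For $z\in\mathfrak a$, consider the test function $\varphi_z(x):=\varphi(x)\varphi(xe^z)-R_\varphi(z)$.

**Lemma 4.1.** *The function $z\mapsto q(\varphi_z)$ defines a tempered distribution. For small real $t\ne0$, its Fourier transform is*
$$\frac{q^-(t)q^+(t)}{1-\Lambda(t)}+\frac{q^-(-t)q^+(-t)}{1-\Lambda(-t)}+(\text{a function holomorphic near }0). \tag{4.2}$$

*Proof.* Put $z_l:=S_l+y'-y$ and
$$\Xi_l(y,y'):=\chi(y)\chi_l(y')\big(\varphi(Y(y))\varphi(Y_l(y'))-R_\varphi(z_l)\big).$$
Let $\omega(z)=\int\hat\omega(t)e^{it(z)}dt$ be a Schwartz function. Proposition 3.3 bounds $|\mathbf E[\omega(z_l)\Xi_l]|$ by $C_\omega e^{-c(|y|+|y'|)}$. Since $\tau(z_l)=\tau(S_l)+O(1)$, (2.2) also bounds it by $C_\omega(1+|l|)^{-4}$. Here $C_\omega$ is a Schwartz seminorm. Taking the geometric mean of the two bounds, we see that
$$\omega\mapsto\sum_{l\in\mathbb Z}\iint\mathbf E[\omega(z_l)\Xi_l]\,dy\,dy'$$
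is a tempered distribution. For compactly supported $\omega$, it equals $\int\omega(z)q(\varphi_z)\,dz$, by (2.8) at the point $y+z$. Its $l$th term is $\int\hat\omega D_l$, where
$$D_l(t):=\iint\mathbf E\big[e^{it(z_l)}\Xi_l\big]\,dy\,dy'=D_{-l}(-t).$$

We claim that for small complex $t$ and $l\ge0$,
$$D_l(t)=\Lambda(t)^lq^-(t)q^+(t)+O(e^{-cl}).$$
The region where $|y|$ or $|y'|$ exceeds $\delta l$ contributes $O(e^{C|t|l-c\delta l})$ to each side, by Proposition 3.3 and (4.1). In the remaining region, the term $R_\varphi(z_l)$ contributes exponentially little, by (2.2) and (2.9). Lemma 2.1 handles the other term, with error $O(e^{C\delta l-cl})$. Choosing $\delta$ small and then shrinking the neighborhood proves the claim.

Each $D_l$ is holomorphic, and $|\Lambda(t)|<1$ for small real $t\neq0$. Summing over $l$ gives (4.2). ∎

The next proposition uses the restriction on the rank.

**Proposition 4.2.** *If $r\le2$, then $q(\varphi)=0$. If $r=3$, then $q(\varphi)^2\le C\int_{\mathfrak a}|R_\varphi|$, with $C$ independent of $\varphi$.*

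*Proof.* Write $a=\tau(a)\lambda+a^\perp$, and fix a small $\delta_0>0$. Let $v\ge0$ be a smooth function on $\mathbb R\times\ker\tau$ that is supported in $(1,1+\delta_0)\times\{|a^\perp|<1\}$ and is positive at $(1+\delta_0/2,0)$. Define
$$w_n(a):=\frac1n\,v\Big(\frac{\tau(a)}n,\frac{a^\perp}{\sqrt n}\Big),\qquad V_n(x):=\int w_n(a)\varphi(xe^a)\,da .$$
Then
$$\int_\Omega V_n^2\le\int w_n^2\cdot\int|R_\varphi|=Cn^{(r-3)/2}\int|R_\varphi| .$$
Put $q:=q(\varphi)$ and $s^2:=\limsup_n\int V_n^2$. It suffices to prove $|q|\le Cs$, with $C$ independent of $\varphi$.

*Step 1: moments along the random flat.* Let $\mathcal B$ be the Brownian motion in $\ker\tau$ whose covariance is the limiting covariance of $S_n^\perp/\sqrt n$. Put $\mathcal I:=\int v(p,\mathcal B_p)\,dp$, a bounded random variable, and $c_1:=\mathbf E\mathcal I>0$. We claim that
$$\mathbf EV_n(Y(0))\to c_1q,\qquad\mathbf EV_n(Y(0))^2-\int V_n^2\to q^2\,\mathbf E\mathcal I^2. \tag{4.3}$$

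Insert (2.8) with $k_1=\lfloor n/2\rfloor$ and $k_2=2n$. Up to exponentially small errors, the two expressions become
$$\sum_k\int\mathbf E\big[w_n(S_k+y)\Phi_k(y)\big]\,dy$$
and
$$\sum_{k,l}\iint\mathbf E\big[w_n(S_k+y)\,w_n(S_l+y')\;\Xi_{l-k}(y,y')\circ T^k\big]\,dy\,dy' .$$
Since $\int(1+|t|)|\hat w_n|\le C/n$, Proposition 3.3 bounds the integrands by $C_\varphi n^{-1}e^{-c|y|}$ and $C_\varphi n^{-2}e^{-c(|y|+|y'|)}$.

Now fix $y,y'$, and let $k/n\to p$ and $l/n\to p'>p$. Approximate $\Phi_k(y)$ and $\Phi_l(y')$ in $L^2$ by functions of boundedly many steps near times $k$ and $l$. By (2.4), $S_k$ and $S_l-S_k$ differ by tight errors from the Cartan projections of two disjoint blocks that avoid those steps. The term $R_\varphi$ tends to 0. By independence and the central limit theorem, the integrands, multiplied by $n$ and $n^2$, tend to
$$\mathbf Ev(p,\mathcal B_p)\;\mathbf E\Phi(y)\qquad\text{and}\qquad\mathbf E[v(p,\mathcal B_p)v(p',\mathcal B_{p'})]\;\mathbf E\Phi(y)\,\mathbf E\Phi(y').$$
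The case $p'<p$ is symmetric. Dominated convergence proves (4.3).

*Step 2: a test at one scale.* Suppose that $q\ne0$ and $s\le\epsilon c_1|q|/5$, where $0<\epsilon<1$. We shall bound $\epsilon$ from below. Put
$$f_n:=\Theta\Big(\frac{4|V_n|}{c_1|q|}-1\Big).$$
For large $n$, Chebyshev's inequality gives $\int_\Omega f_n\le\epsilon$. By (2.7), $V_n(Y(0))-V_n(\Gamma k_\eta)\to0$ a.s. So (4.3) and the Paley–Zygmund inequality give, for large $n$,
$$\mathbf Ef_n(\Gamma k_\eta)\ge c_2,$$
with $c_2>0$ independent of $\varphi$ and $\epsilon$. For large $n$, we also have $\|f_n\|\le e^{Cn}$ and $\|f_n(\,\cdot\,e^{-n\lambda})\|\le e^{C\delta_0n}$.

*Step 3: many scales.* Let $b$ be a large integer and put
$$\Pi_j:=\prod_{j_0\le i\le j}\big(1+f_{b^i}/\epsilon\big).$$
If $j_0$ is large, depending on $\varphi$ and $\epsilon$, then $\|\Pi_j\|\le e^{Cb^j}$. By (2.9),
$$\int\Pi_{j+1}\le2\int\Pi_j+C\epsilon^{-1}\exp\big((C/b+C\delta_0-c)b^{j+1}\big).$$
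Choose $\delta_0$ and $1/b$ so small, independently of $\varphi$ and $\epsilon$, that the exponent is negative. Then $\int_\Omega\Pi_j\le3^j$ when $j_0$ is large.

Put $n:=b^{j+1}$ and $\Pi(\zeta):=\Pi_j(\Gamma k_\zeta)$. Conjugation by $e^{-a}$ does not expand $AN$ when $a\in\mathfrak a^+$, and $\int w_{b^i}\le Cb^i$. Hence, for large $j$, right multiplication by an element of $AN$ within $n^{-2}$ of the identity changes $\log\Pi_j$ by at most 1. The Iwasawa decomposition now gives
$$\int\Pi\,dm\le Cn^C\,3^j .$$
On the other hand, $\log(1+f/\epsilon)\ge f\log(1/\epsilon)$ for $0\le f\le1$, so
$$\mathbf E\log\Pi(\eta)\ge c_2(j-j_0)\log(1/\epsilon).$$
The Lipschitz constant of $\log\Pi$ is at most $Ce^{Cn/b}$. If $b$ was chosen large enough, then (2.3) shows that $\mathbf E\int\log\Pi\,d(x_nm)=\mathbf E\log\Pi(\eta)+o(1)$.

Since $h=2\rho(\lambda)$, inequality (2.10) yields
$$c_2(j-j_0)\log(1/\epsilon)\le Cj$$
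for large $j$. Letting $j\to\infty$ bounds $\epsilon$ below by a constant independent of $\varphi$. ∎

**Corollary 4.3.** *Every test function has charge $0$.*

*Proof.* Only the case $r=3$ remains. Consider four points of $\mathfrak a$ with diameter $L$. We claim that the corresponding four-point correlation of $\varphi$ equals the sum over the three pairings of products of $R_\varphi$, up to $O(e^{-cL})$. If some point is at distance at least $\delta L$ from the others, then all the terms are that small, by (2.9). Otherwise the points form two close pairs, and we apply (2.9) to the two products. This proves the claim.

Let $\omega\in C_c^\infty(\mathfrak a)$ be real, and put $\varphi^\omega:=\int\omega(z)\varphi_z\,dz$. The claim gives
$$\int|R_{\varphi^\omega}|\le C_\varphi\iint|\omega(z)\omega(z')|\big(e^{-c|z-z'|}+e^{-c|z+z'|}\big)\,dz\,dz'\le C_\varphi\|\omega\|_2^2 .$$
By Proposition 4.2 applied to $\varphi^\omega$, the function $z\mapsto q(\varphi_z)$ is in $L^2(\mathfrak a)$. Thus (4.2) is square integrable near $0$.

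Suppose that $q(\varphi)\ne0$. In the region $|t(\lambda)|\le|t|^2$, (2.5) gives $|1-\Lambda(\pm t)|\le C|t|^2$ and $\mathrm{Re}(1-\Lambda(\pm t))\ge c|t|^2$. Also $q^-(t)q^+(t)=q(\varphi)^2+O(|t|)$. So near $0$ in that region, (4.2) has modulus at least $c\,q(\varphi)^2|t|^{-2}$. The integral of $|t|^{-4}$ over the region is comparable to the integral of $|t|^{-2}$ over a disc in $\mathbb R^2$, which diverges. This is a contradiction. ∎

Let $\gamma_n$ be the centered Gaussian density on $\mathfrak a$ with covariance $n$ times the identity.

**Proposition 4.4.** *There are $\delta,c,C>0$ with the following property. For each right-$K$-invariant test function $\varphi$, either*
$$\Big|\int\gamma_n(a-a_0)\,\mathbf E\varphi(Y(a))\,da\Big|\le Ce^{-cn}\|\varphi\|\quad\text{for all }n\ge1\text{ and }|a_0-n\lambda|\le\delta n, \tag{4.4}$$
*or the same statement holds for the walk with law $\check\mu$.*

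*Proof.* Since $d\Lambda(0)\ne0$, we may use $1-\Lambda$ as one coordinate on a small polydisc about $0$. Let $\Sigma:=\{\Lambda=1\}$ in that polydisc, a connected complex manifold. We first show that $q^+$ or $q^-$ vanishes on $\Sigma$.

If $r=1$, then $\Sigma=\{0\}$, and this is Corollary 4.3. Let $r\ge2$. By Corollary 4.3, (4.2) vanishes. Clearing denominators and continuing analytically, we get
$$q^-(t)\,q^+(t)\,(1-\Lambda(-t))=0\qquad(t\in\Sigma).$$
On $\Sigma$ we have $\log\Lambda(-t)=-Q(t)+O(|t|^3)$. This is not identically zero, since $Q$ does not vanish on the tangent space $\{t(\lambda)=0\}$. Hence $q^+$ or $q^-$ vanishes on $\Sigma$.

Suppose that $q^+$ does. Then $q^+=(1-\Lambda)\tilde q$, where $\tilde q$ is holomorphic and $|\tilde q|\le C\|\varphi\|$ on a fixed neighborhood of $0$. In the following reductions, all errors are $O(e^{-cn}\|\varphi\|)$.

Put $l_1:=\lfloor n/2\rfloor$ and $l_2:=2n$. By (2.8), (2.2) and the Gaussian tail, the integral in (4.4) may be replaced by
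$$\sum_{l_1\le l<l_2}\int_{|y|\le C\delta n}\mathbf E\big[\gamma_n(S_l+y-a_0)\Phi_l(y)\big]\,dy .$$
Write $\gamma_n$ as a Fourier integral, and restrict that integral to a small fixed cube $\mathcal C$ about $0$ with an edge parallel to $\tau$. If $\delta$ is small, Lemma 2.1 and (4.1) turn the sum into
$$(2\pi)^{-r}\int_{\mathcal C}e^{-n\langle t,t\rangle/2-it(a_0)}\,\ell_t^-(1)\,\tilde q(t)\,\big(\Lambda(t)^{l_1}-\Lambda(t)^{l_2}\big)\,dt .$$

For $t\in\mathcal C$, small real $s$, and $l\le2n$, (2.5) gives
$$\big|e^{-i(t+is\tau)(a_0)}\Lambda(t+is\tau)^l\big|\le\exp\big(s(\tau(a_0)-l)+Cs^2n\big).$$
Move the contour by $is\tau$, with $s<0$ for the term $l_1$ and $s>0$ for the term $l_2$. If $|s|$ is small compared with the side of $\mathcal C$, then the shifted integrals are exponentially small. So are the boundary terms, because of the Gaussian factor. This proves (4.4).

If instead $q^-$ vanishes on $\Sigma$, apply the same argument to $\mathbf E\varphi(Y(-a-\Delta))$, using the slabs at times $-l$. By stationarity, the summands become
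$$\mathbf E\big[\Phi(y)\,\gamma_n(S_l-y-\Delta\circ T^l-a_0)\big].$$
Lemma 2.1 now produces the factor $q^-(t)\,\ell_t^+(e^{-it(\Delta)})$, and the rest is unchanged.

Finally, for the reflected walk $(x_{-n})$, the frame is $Fe^{-\Delta}w_0$ and the Lyapunov vector is $\iota\lambda$, where $\iota:=-\mathrm{Ad}\,w_0$ is an isometry of $\mathfrak a$. The flat of that walk is $a\mapsto Y(-\iota a-\Delta)w_0$. Since $\varphi$ is $K$-invariant, the estimate just obtained is (4.4) for $\check\mu$. ∎

## §5. Proof of Theorem 1.1

Suppose that $h=2\rho(\lambda)$. Let $D$ be large; asymptotic notation refers to $D\to\infty$.

Since $\Gamma$ is not cocompact, there is a point $o_D\in\Omega/K$ at distance $D$ from the base point. The unit ball about $o_D$ has measure at least $e^{-C_0D}$, because $\Gamma$ has at most $Ce^{CD}$ elements $x$ with $|x|\le2D+2$. Put
$$\psi(x):=\exp\big(-6C_0\,\mathrm{dist}(xK,o_D)\big),\qquad p:=\int\psi\ge e^{-2C_0D}.$$
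Both $\|\psi\|$ and the Lipschitz constant of $\log\psi$ are bounded independently of $D$.

Apply Proposition 4.4 to $\psi-p$. The argument below works equally for $\mu$ and $\check\mu$, so we may assume that (4.4) holds. Define
$$H(a):=\mathbf E\psi(Y(a)),\qquad H^\circ(a):=\mathbf E\psi(\Gamma k_\eta e^a).$$
There is a constant $b$ such that for $n\ge bD$, the convolution $\gamma_n*H$ lies between $p/2$ and $2p$ on the ball $\{|a-n\lambda|\le\delta n\}$. Since $\log H$ is Lipschitz, it follows that
$$H(a)\le Cn^{r/2}p\qquad(n\ge bD,\ |a-n\lambda|\le\delta n). \tag{5.1}$$

From now on, $n:=\lceil bD\rceil$, with $b$ a sufficiently large constant. In $(\gamma_n*H)(n\lambda)$, the points farther than $\delta n$ from $n\lambda$ contribute $o(p)$, because $H\le1$. By (5.1), so do those at distance between $n^{2/3}$ and $\delta n$. Hence there is a point $a_*$ with
$$|a_*-n\lambda|\le n^{2/3},\qquad H(a_*)\ge p/4. \tag{5.2}$$
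We shall contradict (5.2).

First, for each fixed $C'$,
$$H^\circ(y)\le CD^Cp\qquad(y\in\mathfrak a^+,\ |y|\le C'D). \tag{5.3}$$
To see this, let $k$ be a large multiple of $D$ and condition on $(g_j)_{j>k}$. By (2.2) and (2.6), with conditional probability at least $1/2$, we have $|S_k-k\lambda|\le\delta k/4$ and $u_k\le C$. On this event, $Y(S_k+y)$ is within bounded distance of $(\Gamma k_\eta e^y)\circ T^k$, a point that is determined by the conditioning. Therefore
$$H^\circ(y)\le C\int_{|a-k\lambda|\le\delta k}H(a)\,da,$$
and (5.1) gives (5.3).

Now let $k$ be the first nonnegative time at which
$$\mathrm{mar}(a_*-S_k)<C_*u_k,$$
and put $y:=a_*-S_k$. By (2.6) and (2.2), the events $k=0$ and $k>2n$ have probability at most $Ce^{-cn}$, which is $o(p)$ for large $b$. So suppose that $1\le k\le2n$. The increments of $S$ and $u$ are bounded, so
$$|\mathrm{mar}(y)-C_*u_k|\le C,\qquad|y|\le Cn. \tag{5.4}$$
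This is the essential use of finite support.

If $u_k+|y|\le D/2$, then $Y(a_*)=Y_k(y)$ projects to within $D/2$ of the base point of $\Omega/K$. In that case $\psi(Y(a_*))\le e^{-3C_0D}=o(p)$.

If $u_k+|y|>D/2$, we claim that for a small constant $\delta_1>0$,
$$u_k\ge\delta_1D\qquad\text{or}\qquad|S_k-k\lambda|\ge\delta_1D. \tag{5.5}$$
Suppose that both fail. By (5.2), $y$ is within $2\delta_1D$ of the line $\mathbb R\lambda$, and $|y|\ge D/4$. Since $\lambda$ is interior to the chamber, this gives $|\mathrm{mar}(y)|\ge cD$, with $c$ independent of $\delta_1$. That contradicts (5.4) when $\delta_1$ is small.

For a fixed $j\le2n$, let $E_j$ be the event that (5.5) holds with $j$ in place of $k$. By (2.2), (2.6) and the boundedness of the steps,
$$\mathbf P\big[E_j\mid(g_i)_{i>j}\big]\le Ce^{-cD}.$$
On the event $k=j$, (5.4), (2.7) and the Lipschitz bound on $\log\psi$ give
$$\psi(Y(a_*))\le C\int_{y'\in\mathfrak a^+,\ |y'|\le Cn}\psi(\Gamma k_\eta e^{y'})\circ T^j\,dy' .$$
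The right side depends only on $(g_i)_{i>j}$, and its mean is at most $CD^Cp$ by (5.3). Multiply by $\mathbf 1_{E_j}$, take expectations, and sum over $j\le2n$. We obtain
$$H(a_*)\le o(p)+CD^Ce^{-cD}p=o(p),$$
which contradicts (5.2). Hence $h<2\rho(\lambda)$.

We now remove the assumptions made at the start of Section 2. Dividing $G$ by its center and its compact factors changes $\Gamma$ by a finite kernel, and affects none of $B$, $\nu$, $h$ and $\lambda$. After that, $G$ is a product of groups $G_i$ in which the projections of $\Gamma$ are irreducible lattices. At least one of these is not cocompact. The entropy $h$ is at most the sum of the entropies of the projected walks, while $2\rho(\lambda)$ is additive over the factors. By (2.10), each factor satisfies the weak inequality, and we have shown that one satisfies it strictly. So $h<2\rho(\lambda)$ in general.

It remains to bound the dimension. Put $\epsilon:=(2\rho(\lambda)-h)/2$, and let
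$$f_n(\zeta):=\sum_x\mu^{*n}(x)J(x,\zeta).$$
Then $\int f_n\,dm=1$, and $\log f_n$ has Lipschitz constant at most $e^{C_1n}$. Also, $f_n(\eta)\ge\mu^{*n}(x_n)e^{2\rho(S_n)}$. By the Shannon theorem and the ergodic theorem, almost surely $f_n(\eta)\ge e^{\epsilon n}$ for all large $n$.

The $e^{-C_1n}$-neighborhood of $\{f_n\ge e^{\epsilon n}\}$ lies in $\{f_n\ge e^{\epsilon n-1}\}$, so it has measure at most $e^{1-\epsilon n}$. Thus $\{f_n\ge e^{\epsilon n}\}$ is covered by $Ce^{(C_1\dim B-\epsilon)n}$ balls of radius $2e^{-C_1n}$. It follows that $\nu$ is carried by a set of Hausdorff dimension at most $\dim B-\epsilon/C_1$. In particular, $\nu$ is singular. ∎
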